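\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title[(for an open dense set of rooms)]{Everything is illuminated in a typical polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sm}{\smallsetminus}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We show that Straus's illumination problem has an affirmative answer for typical polygons. For every $n$ there is an open dense set of $n$-gons, with no restriction on their angles, in which any two points are joined by a billiard trajectory. For rational angles we give an explicit sufficient condition on the side lengths. We also make effective the finiteness theorems of Eskin-Filip-Wright \cite{EFW} and Apisa-Wright \cite{AW}: on a translation surface of genus $g$ which is not a torus cover, there are fewer than $256g^4$ periodic points, and each point is finitely blocked from fewer than $256g^4$ others. Both results are obtained by differentiating the torsion relations of Filip \cite{F2}.
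\end{abstract}

\maketitle

\section{Introduction}

A \emph{polygon} is a closed planar region bounded by a simple polygonal curve, with no angle equal to $\pi$. Listing the vertices identifies the set $\cP_n$ of $n$-gons with an open subset of $\R^{2n}$. A polygon is \emph{rational} if its angles lie in $\pi\Q$. Billiard trajectories are not allowed to pass through vertices. Two points \emph{illuminate each other} if some trajectory joins them. They are \emph{finitely blocked} if there is a finite set, containing neither of them, which meets all such trajectories. The same terms are used for straight segments on a translation surface. We call a polygon \emph{totally illuminated} if any two distinct interior points illuminate each other.

In the 1950's Straus asked whether a mirrored room is illuminable from every one of its points, and whether it is illuminable from at least one; see \cite{Klee}. Tokarsky \cite{Tok} found polygons for which the first answer is negative, and further examples appear in \cite{Wol, dWT}. Leli\`evre, Monteil and Weiss \cite{LMW} proved that in a rational polygon each point fails to illuminate only finitely many points. Wolecki \cite{Wol}, following work of Apisa and Wright \cite{AW}, proved that only finitely many pairs fail. These theorems require rational angles, and they do not say when the exceptional set is empty. Our first result answers both of Straus's questions for typical polygons.

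\begin{thm}\label{thm: open dense}
For every $n$, there is an open dense subset of $\cP_n$ consisting of totally illuminated polygons. The lengths of the trajectories needed to join all pairs of interior points are locally bounded on this subset.
\end{thm}

The side lengths of a rational $n$-gon satisfy two independent linear equations with algebraic coefficients, expressing that the boundary closes up. We say that it has \emph{independent sides} if there are no others, that is, if the lengths span a space of dimension $n-2$ over $\overline{\Q}$. For given rational angles, this excludes only countably many hyperplanes.

\begin{thm}\label{thm: rational}
Let $P$ be a non-convex rational polygon with independent sides. Then no two distinct interior points of $P$ are finitely blocked. In particular $P$ is totally illuminated.
\end{thm}

The closest earlier results are those of Apisa \cite{Ap} on generic surfaces in strata, and of Apisa and Wright \cite{AW} on certain triangles whose orbit closures were computed in \cite{MW}. We do not compute any orbit closure. We use only that a reflex vertex provides a second holomorphic form on the unfolding. Passing from rational to arbitrary polygons by approximation goes back to Katok and Zemlyakov \cite{KZ}. To obtain an open set in Theorem \ref{thm: open dense} we must also treat points tending to vertices, which we do in \S\ref{sec: vertices}.

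Our second topic is the size of the exceptional set when it is not empty. A nonsingular point of a translation surface is \emph{periodic} if marking it does not increase the dimension of the $\GL_2^+(\R)$-orbit closure. A surface is a \emph{torus cover} if its absolute periods form a lattice. Any other surface has finitely many periodic points, by M\"oller \cite{Mo} for lattice surfaces and by Eskin, Filip and Wright \cite{EFW} in general. For lattice surfaces Shinomiya \cite{Sh} gave a bound involving the Veech group. We know of no earlier explicit bound in terms of the genus alone.

\begin{thm}\label{thm: periodic}
Let $M$ be a translation surface of genus $g$, without marked points, which is not a torus cover. Let $d$ be the complex dimension of its orbit closure. Then $M$ has at most $d^2(4g-3)(4g-4)$ periodic points. This is less than $256g^4$, and less than $64g^2$ if $M$ is a lattice surface.
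\end{thm}

\begin{cor}\label{cor: blocking}
On a translation surface of genus $g$ which is not a torus cover, each point is finitely blocked from fewer than $256g^4$ points. In particular it illuminates all but fewer than $256g^4$ points.
\end{cor}

Filip \cite{F2}, extending \cite{Mo}, showed that the linear equations of an orbit closure are satisfied by other holomorphic forms besides the one defining the flat structure. We differentiate these identities, along the space of polygons in \S\ref{sec: unfoldings} and along a Teichm\"uller disk in \S\ref{sec: counting}. The idea of differentiating a torsion condition is due to Manin \cite{Ma}, and Buium \cite{Bu} used it to obtain explicit bounds over function fields.

We do not settle the question whether \emph{every} polygon is illuminable from some point. Nor do we show that the set in Theorem \ref{thm: open dense} has full measure.

\section{Preliminaries}

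A translation surface is a triple $M=(X,\omega,\Sigma)$. Here $\omega$ is a nonzero holomorphic 1-form on a compact Riemann surface $X$, and $\Sigma$ is a finite set of labeled points containing its zeros. Straight segments are required to avoid $\Sigma$, except at their endpoints. The class of $\omega$ in $H^1(X,\Sigma;\C)$ gives local coordinates on the stratum of $M$. We write $p:H^1(X,\Sigma;\C)\to H^1(X;\C)$ for the natural map, and identify the cohomology groups of nearby surfaces.

\subsection{Orbit closures}
Let $G=\GL_2^+(\R)$, and let $B$ be the group of lower triangular matrices with positive diagonal. Let $a_t=\operatorname{diag}(e^{-t},e^t)$ and let $r_\theta$ be the rotation by $\theta$. An \emph{affine invariant manifold} is a closed, irreducible, $G$-invariant analytic subset of a stratum which is locally a finite union of linear subspaces defined over $\R$.

\begin{thm}[Eskin-Mirzakhani-Mohammadi \cite{EM, EMM}]\label{thm: EMM}
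For every $M$, the set $\cN=\overline{GM}$ is an affine invariant manifold, and it equals $\overline{BM}$. For every $t_0$ and every open interval $I$, the surfaces $c\,a_tr_\theta M$ with $c>0$, $t\geq t_0$, $\theta\in I$ are dense in $\cN$. Each stratum contains countably many affine invariant manifolds.
\end{thm}

The singular locus of $\cN$ is closed and invariant, so it does not contain $M$. Thus near $M$, the set $\cN$ coincides with one subspace $T\subset H^1(X,\Sigma;\C)$, its \emph{tangent space}.

\begin{thm}[Wright \cite{Wr}, Filip \cite{F1,F2}]\label{thm: Filip}
The field of definition $k$ of $T$ is a totally real number field. For an embedding $\iota:k\to\R$, let $T^\iota$ be the corresponding Galois conjugate of $T$. The spaces $p(T^\iota)$ are linearly independent, and at every surface of $\cN$ near $M$:
\begin{enumerate}
\item[(a)] $p(T^\iota)$ is spanned by classes of holomorphic forms and their conjugates;
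\item[(b)] if the absolute class of a holomorphic form lies in $p(T^\iota)$, then its relative class lies in $T^\iota$.
\end{enumerate}
\end{thm}

Part (b) is the splitting theorem of \cite{F2}.\subsection{Marked points}
These theorems allow $\Sigma$ to contain regular points of $\omega$, as one sees by passing to a cover branched over such points. We write $(M,x)$ and $(M,x,y)$ for $M$ with additional points marked. We will use three results of \cite{LMW}.

\begin{prop}\label{prop: LMW}
\begin{enumerate}
\item[(a)] Forgetting additional marked points gives an open map from the orbit closure of the marked surface to $\overline{GM}$. In particular it is surjective on tangent spaces.
\item[(b)] For each $m$, the surfaces $(M,x,y)$ on which $x$ and $y$ are blocked by at most $m$ points form a closed invariant set.
\item[(c)] If a nonempty open set of pairs on $M$ is finitely blocked, then $M$ is a torus cover.
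\end{enumerate}
\end{prop}

\begin{lem}\label{lem: relation}
Let $x\in X\sm\Sigma$ be periodic, let $\gamma$ be a path from $\Sigma$ to $x$, and let $\iota$ be an embedding of $k$. Then there is $\lambda\in H_1(X,\Sigma;\C)$ such that
$$\int_\gamma\eta=\int_\lambda\eta$$
on every surface near $(M,x)$ in $\overline{G(M,x)}$, for every holomorphic form $\eta$ whose absolute class lies in $p(T^\iota)$.
\end{lem}

\begin{proof}
The tangent space $T'$ of $\overline{G(M,x)}$ projects isomorphically to $T$. Extend $\iota$ to the field of definition of $T'$. Then $T'^{\,\iota}$ projects isomorphically to $T^\iota$, so it satisfies an equation $c(\gamma)=c(\lambda)$. Now apply Theorem \ref{thm: Filip}(b) to $T'$.
\end{proof}

\section{Marked points on unfoldings}\label{sec: unfoldings}

In this section we prove Theorem \ref{thm: rational}. Let $P$ be as in its statement, with angles $\theta_1,\dots,\theta_n$ and $\theta_1>\pi$. Put $\kappa_i=1-\theta_i/\pi$. Then $|\kappa_i|<1$, $\sum\kappa_i=2$ and $\kappa_1<0$. For an $n$-tuple $u$ of distinct complex numbers, let
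$$\omega_u=\prod_i(v-u_i)^{-\kappa_i}\,dv .$$
The metric $|\omega_u|$ makes the $v$-sphere a flat surface $S_u$, with cone angle $2\theta_i$ at $u_i$. Let $X_u\to S_u$ be the minimal branched cover on which $\omega_u$ is single-valued, and let $\Sigma$ be the preimage of $\{u_i\}$.

For real $u$, the surface $S_u$ is the double of a (possibly immersed) polygon. By the Schwarz-Christoffel formula, after rescaling $P$ there is a real $u^0$ for which $S=S_{u^0}$ is the double of $P$. Then $M=(X_{u^0},\omega_{u^0},\Sigma)$ is the unfolding of $P$. We are free to choose which non-vertex boundary point corresponds to $v=\infty$, and we always choose it away from the points under discussion. Let $\cN=\overline{GM}$, with tangent space $T$, and put
$$\eta_u=\frac{\omega_u}{v-u_1}.$$
Since $\kappa_1<0$, the exponent of $\eta_u$ at each $u_i$ is greater than $-1$. Also $\eta_u$ is regular at infinity. So $\eta_u$ is holomorphic on $X_u$.

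\begin{lem}\label{lem: family}
For all complex $u$ near $u^0$ and all $c\in\C^*$, the surface $(X_u,c\,\omega_u,\Sigma)$ belongs to $\cN$, and $[\eta_u]\in T$. Moreover $M$ is not a torus cover.
\end{lem}

\begin{proof}
The group $H_1(X,\Sigma)$ is generated by lifts of the sides of $P$. For real $u$ near $u^0$, the period of such a lift is a fixed root of unity times the corresponding side length. Since $P$ has independent sides, any linear equation with algebraic coefficients satisfied by $[\omega_{u^0}]$ is a consequence of the two closing equations. It is therefore satisfied by $[\omega_u]$ for all real $u$ near $u^0$. As $[\omega_u]$ is holomorphic in $u$, it is satisfied for all complex $u$ near $u^0$.

Applying this to the equations of $T$ gives $[\omega_u]\in T$, and hence the first assertion. Since $\omega_u$ has a positive exponent at $u_1$, we may differentiate its periods under the integral sign without boundary terms. This gives $\kappa_1[\eta_u]=\partial_{u_1}[\omega_u]\in T$.

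If $M$ were a torus cover, the absolute classes of $\omega_{u^0}$ and $\overline{\omega}_{u^0}$ would span a subspace defined over $\Q$. By the same argument it would contain the class of $\eta_{u^0}$. Being holomorphic, $\eta_{u^0}$ would be a multiple of $\omega_{u^0}$, which it is not.
\end{proof}

\begin{prop}\label{prop: free}
Let $x,y\in X_{u^0}\sm\Sigma$.
\begin{enumerate}
\item[(a)] The point $x$ is not periodic. Thus $\overline{G(M,x)}$ contains $(M,x')$ for all $x'$ near $x$.
\item[(b)] If $x$ and $y$ have distinct images in $S$, then $\overline{G(M,x,y)}$ contains $(M,x',y')$ for all $(x',y')$ near $(x,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use $v$ as a local coordinate near $x$ and $y$. We denote the coordinates of these points by the same letters, and write $\alpha(x)$ for the coefficient of $dv$ in a form $\alpha$ at $x$.

(a) Suppose $x$ is periodic, and take $\gamma,\lambda$ from Lemma \ref{lem: relation} with $\iota$ the identity. Over $(X_u,\omega_u)$, the orbit closure of $(M,x)$ contains a unique nearby point $x(u)$. It is holomorphic in $u$, and is determined by the equation $\int_\gamma\omega_u=\int_\lambda\omega_u$. This equation is unchanged if we add the same constant to $v$ and to all $u_i$. Hence
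\begin{equation}\label{eq: translation}
\sum_i\partial_{u_i}x=1 .
\end{equation}
Fix $i$ and consider the holomorphic form
$$\alpha_u=(v-u_i)\eta_u=\omega_u+(u_1-u_i)\eta_u ,$$
whose class lies in $T$. Its exponent $e$ at $u_i$ is positive, and $\partial_{u_i}\alpha_u=-e\,\eta_u$. By Lemma \ref{lem: relation},
$$\int_\gamma\alpha_u=\int_\lambda\alpha_u,\qquad \int_\gamma\eta_u=\int_\lambda\eta_u$$
for all $u$ near $u^0$. Differentiate the first identity with respect to $u_i$. Since $e>0$, the endpoints in $\Sigma$ contribute no boundary terms, and we get
$$\alpha_u(x)\,\partial_{u_i}x-e\int_\gamma\eta_u=-e\int_\lambda\eta_u .$$
By the second identity, $\alpha_u(x)\,\partial_{u_i}x=0$. But $\alpha_u(x)\neq0$, so $\partial_{u_i}x=0$ for every $i$. This contradicts \eqref{eq: translation}.

(b) Let $T''$ be the tangent space of $\overline{G(M,x,y)}$. The kernel $K$ of $T''\to T$ is a subspace of $\C^2$, recording the motions of $x$ and $y$ on the fixed surface $M$. We must show that $K=\C^2$. By (a) and Proposition \ref{prop: LMW}(a), $K$ projects onto each coordinate. So if $K\ne\C^2$, then $T''$ satisfies an equation
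$$a\,c(\gamma_x)+b\,c(\gamma_y)=c(\lambda),\qquad ab\neq0,$$
where $\gamma_x,\gamma_y$ are paths from $\Sigma$ to $x,y$, and $\lambda\in H_1(X,\Sigma;\C)$. Move the two points along $K$, with nonzero velocities $\dot x,\dot y$. By Theorem \ref{thm: Filip}(b), the equation holds throughout this motion for both $\eta=\eta_{u^0}$ and $(v-u_1^0)\eta$. Differentiating gives
\begin{align*}
a\,\eta(x)\dot x+b\,\eta(y)\dot y&=0,\\
(x-u^0_1)\,a\,\eta(x)\dot x+(y-u^0_1)\,b\,\eta(y)\dot y&=0 .
\end{align*}
Hence $x$ and $y$ have the same $v$-coordinate, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rational}]
Let $x,y\in X_{u^0}\sm\Sigma$ have distinct images in $S$, and suppose they are finitely blocked. By Propositions \ref{prop: free}(b) and \ref{prop: LMW}(b), so are all nearby pairs. By Proposition \ref{prop: LMW}(c), $M$ is a torus cover, contradicting Lemma \ref{lem: family}. A finite blocking set for two distinct interior points of $P$ would lift to one for such a pair $x,y$. So no such set exists.
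\end{proof}

Note that we have also shown that any two distinct regular points of $S$ are joined by a geodesic avoiding the cone points.

\section{Illumination near the vertices}\label{sec: vertices}

A point near a reflex vertex does not see all the rays issuing from that vertex. We therefore need geodesics ending at vertices, with some control on their directions.

\subsection{Framed surfaces}
Fix the labels of two points $z,z'\in\Sigma$, possibly equal. A \emph{framing} of a surface is a choice of a horizontal ray leaving $z$ to the right, and of a horizontal ray leaving $z'$ to the left. Framed surfaces form a finite cover of the stratum, to which the action of the universal cover of $G$ lifts. In particular $B$ acts on it.

A segment from $z$ to $z'$ is \emph{framed} if, for some $|\alpha|<\pi/2$, its directions at both ends are obtained by rotating the chosen rays through $\alpha$. We call $\alpha$ its \emph{angle}. Let $\mathcal C$ be the set of framed surfaces with no framed segment. It is closed, because segments persist under perturbation. It is $B$-invariant, because $B$ preserves the right half-plane.

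\begin{lem}\label{lem: framed}
Let $\widetilde M$ be a framing of a surface $M$, and let $\widetilde\cN\ni\widetilde M$ be an irreducible component of the preimage of $\cN=\overline{GM}$. If some surface in $\widetilde\cN$ has a framed segment, then $\widetilde M$ has framed segments of arbitrarily small angle.
\end{lem}

\begin{proof}
Suppose $\widetilde M$ has no framed segment with $|\alpha|<\varepsilon$. For $|\theta|<\varepsilon/2$, the surface $c\,a_tr_\theta\widetilde M$ then has none with $|\tan\alpha|<e^{2t}\tan(\varepsilon/2)$. So all limit points of these surfaces as $t\to\infty$ lie in $\mathcal C_0=\mathcal C\cap\widetilde\cN$. By Theorem \ref{thm: EMM} and finiteness of the cover, $\mathcal C_0$ projects onto $\cN$. Hence it has nonempty interior in $\widetilde\cN$.

The boundary of $\mathcal C_0$ in $\widetilde\cN$ is closed, nowhere dense and $B$-invariant, and so is its image in $\cN$. By Theorem \ref{thm: EMM}, this image is a countable union of affine invariant manifolds of smaller dimension. So the boundary has real codimension at least two, and cannot separate the connected regular locus of $\widetilde\cN$. Therefore $\mathcal C_0=\widetilde\cN$, contrary to assumption.
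\end{proof}

\subsection{Geodesics with prescribed directions}
We return to the notation of \S\ref{sec: unfoldings}, and assume in addition that $P$ has no right angle. Geodesics on $S_u$ are understood to have no cone points in their interior.

\begin{lem}\label{lem: some geodesic}
Suppose that $i\neq j$, or that $i=j$ and $\theta_i>\pi$. Then for some $u$ there is a geodesic on $S_u$ from $u_i$ to $u_j$.
\end{lem}

\begin{proof}
If $i\ne j$, take $u$ real with $u_i$ and $u_j$ adjacent. The interval between them is a geodesic.

Suppose $i=j$. There is a set $I$ of convex vertices with $\kappa_I=\sum_{l\in I}\kappa_l\in(\frac12,1)$. Indeed, either one convex vertex will do, or all of them have $\kappa_l<\frac12$, and we add them one at a time until the sum exceeds $\frac12$. Take $u$ real with $u_i=-1$, with $|u_l|<\varepsilon$ for $l\in I$, and with the remaining $u_l$ greater than $1/\varepsilon$. As $\varepsilon\to0$, a constant multiple of $\omega_u$ converges to $(v+1)^{-\kappa_i}v^{-\kappa_I}dv$, locally uniformly away from $0$ and $\infty$.

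A primitive of the limit form maps the upper half-plane onto a region bounded by a segment and two rays. This region has an acute corner at the image of $0$ and a reflex corner at the image of $-1$. It contains the perpendicular from the reflex corner to the ray issuing from the acute corner. This perpendicular persists for small $\varepsilon$, and its double is a geodesic loop at $u_i$.
\end{proof}

\begin{prop}\label{prop: directions}
Let $x,y\in S$ be either distinct, or both equal to a reflex vertex. At each of $x,y$ which is a vertex, fix a direction. Then there is a geodesic from $x$ to $y$ which, at each endpoint that is a vertex, makes an angle less than $\pi$ with the fixed direction.
\end{prop}

\begin{proof}
The case of two regular points was settled in \S\ref{sec: unfoldings}.

Suppose that $x$ is a vertex and $y$ is not. Choose lifts $z,z'$ of $x,y$, mark $z'$, and rotate and frame the surface so that the ray at $z$ projects to the fixed direction. Moving $z'$ over $X_{u^0}\sm\Sigma$ gives a connected holomorphic family of framed surfaces. By Proposition \ref{prop: free}(a), an open part of this family lies over the orbit closure of the marked surface. By analytic continuation, the whole family lies in one irreducible component of the preimage of this orbit closure. Placing $z'$ on the chosen ray, close to $z$, produces a framed segment. Now apply Lemma \ref{lem: framed}.

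Suppose that $x=u_i^0$ and $y=u_j^0$. Take $u^*$ and a geodesic on $S_{u^*}$ from Lemma \ref{lem: some geodesic}, and join $u^0$ to $u^*$ by a path of complex configurations. Lift the geodesic to $X_{u^*}$, let $z,z'$ be its endpoints, and choose $c^*$ so that it points to the right on $(X_{u^*},c^*\omega_{u^*})$. Its two ends define a framing.

Continue this framing over the universal cover of the space of pairs $(u,c)$. This gives a connected holomorphic family of framed surfaces. By Lemma \ref{lem: family} and analytic continuation, the family lies in one irreducible component of the preimage of $\cN$. It contains a surface with a framed segment. It also contains framings of all rotations of $M$. Their rays project to directions $\psi+t$ at $x$ and $\psi'+t$ at $y$, where $\psi,\psi'$ are fixed and $t$ ranges over $\R$.

The set of $t$ for which $\psi+t$ makes an angle less than $\pi$ with the fixed direction at $x$ is periodic, of density $\min(1,\pi/\theta_i)>\frac12$. The same holds at $y$. So some $t$ satisfies both conditions, and we apply Lemma \ref{lem: framed} to the corresponding framed surface.
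\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: open dense}]
The convex polygons form an open subset of $\cP_n$, on which the theorem is trivial. Among the non-convex polygons, those which are rational, have no right angle and have independent sides are dense. So it suffices to show that such a $P$ has a neighborhood in which any two distinct interior points are joined by a trajectory of bounded length.

If not, there are polygons $P_m\to P$ and distinct interior points $x_m,y_m\in P_m$ not joined by any trajectory of length at most $m$. Passing to a subsequence, assume that $x_m\to x$ and $y_m\to y$. If $x$ is a vertex, assume also that the direction in which $x_m$ is seen from the corresponding vertex of $P_m$ converges, and likewise for $y$.

If $x=y$ and this point is not a reflex vertex, then the segment $[x_m,y_m]$ lies in $P_m$ for large $m$, a contradiction. Otherwise regard $P$ as one face of $S$, and let $\gamma$ be the geodesic given by Proposition \ref{prop: directions} for the limiting directions. Develop a thin neighborhood of $\gamma$ into the plane, including at a vertex endpoint all directions making an angle less than $\pi$ with $\gamma$. We obtain a neighborhood of a segment, slit along the continuation of the segment beyond each vertex endpoint.

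For large $m$ the double of $P_m$ admits the same development, with the endpoints slightly displaced. The points $x_m,y_m$ develop to points which converge to the two ends, at angles bounded away from the slits. The segment between them therefore avoids the slits. It projects to a billiard trajectory in $P_m$ from $x_m$ to $y_m$, whose length converges to that of $\gamma$. This is again a contradiction.
\end{proof}

\section{Counting periodic points}\label{sec: counting}

In this section $M=(X,\omega,\Sigma)$ is as in Theorem \ref{thm: periodic}. Let $\mu_\xi$ be the order of the zero $\xi\in\Sigma$, and put
$$\Theta=\sum_{\xi\in\Sigma}(\mu_\xi+1)\leq4g-4 .$$
We will construct a nonzero meromorphic function of degree at most $d^2\Theta(\Theta+1)$ which vanishes at all periodic points.

\subsection{A second holomorphic form}
If $k=\Q$ and $\dim p(T)=2$, then $M$ is a torus cover. Hence, by Theorem \ref{thm: Filip}, some $p(T^\iota)$ contains a holomorphic form $\eta$ which is not a multiple of $\omega$.

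For $|\tau|<1$ let $M_\tau\in GM$ be the surface with flat coordinate $w=z+\tau\bar z$, where $z$ is a flat coordinate on $M$. These surfaces form a holomorphic family. The holomorphic forms in the flat subspace $p(T^\iota)$ have constant dimension, so $\eta$ extends to a holomorphic family $\eta_\tau$ of such forms. Their relative classes
$$c(\tau)=\sum_j c_j\tau^j$$
lie in $T^\iota$. Let $m$ be the dimension of the span of the $c_j$, so that $1\le m\le d$. Let
$$\Phi(w,\tau)=\sum_l f_l(w)\tau^l$$
be the multi-valued primitive of $\eta_\tau$ based at a point $\xi_0\in\Sigma$. Near a zero $\xi$, with $w$ centered there, $\Phi$ is a power series in $w^{1/(\mu_\xi+1)}$ whose coefficients are holomorphic in $\tau$. Let $\beta_\xi$ be the least non-integer exponent of $w$ occurring in this series. Put $\beta_\xi=\infty$ if there is none, or if $\xi$ is a regular point.

The number of periodic points is constant on $GM$. Replacing $M$ by a generic nearby $M_\tau$ changes $\tau$ by a M\"obius transformation and $w$ by a nonvanishing holomorphic factor. So we may assume that:
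\begin{itemize}
\item $c_0,\dots,c_{m-1}$ form a basis for the span of all the $c_j$;
\item for each $\xi$ with $\beta_\xi<\infty$, the coefficient of $w^{\beta_\xi}$ does not vanish at $\tau=0$.
\end{itemize}

Write $f=f_0$, so that $f'=\eta/\omega$. For $j\geq1$, the derivative $f^{(j)}$ with respect to $z$ is a meromorphic function on $X$ of degree at most $j\Theta$. It is not identically zero. Otherwise $f'$ would be a nonconstant polynomial in $z$, one of its derivatives would be a single-valued function $az+b$ with $a\neq 0$, and $\omega$ would be exact.

\subsection{Equations for periodic points}
Let $\mathcal A\to X$ be the bundle of affine lines with charts $(z,s)$ and transition maps $(z,s)\mapsto(z+a,s+\bar a)$. Near a zero we take $z$ centered at that zero. The equation $s=\bar z$ defines a smooth section of $\mathcal A$. Expand
\begin{equation}\label{eq: expansion}
\Phi(z+\tau s,\tau)=\sum_j\Phi_j(z,s)\tau^j,\qquad
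\Phi_j(z,s)=\sum_{i=0}^j\frac{s^i}{i!}f_{j-i}^{(i)}(z).
\end{equation}
Continuation along a loop adds to $\Phi_j$ the corresponding period of $c_j$. For $j\ge m$, write $c_j=\sum_{l<m}a_{jl}c_l$ and set
$$F_j=\Phi_j-\sum_{l<m}a_{jl}\Phi_l .$$
Then $F_j$ is a single-valued meromorphic function on $\mathcal A$, holomorphic over $X\sm\Sigma$. It is a polynomial of degree $j$ in $s$, with leading coefficient $f^{(j)}/j!$.

Let $x$ be periodic. Lemma \ref{lem: relation}, applied on the surfaces $M_\tau$ with a path from $\xi_0$ to $x$, says that $\Phi(x+\tau\bar x,\tau)=c(\tau)(\lambda)$. Comparing coefficients gives $\Phi_j(x,\bar x)=c_j(\lambda)$ for all $j$. Hence
\begin{equation}\label{eq: vanish}
F_j(x,\bar x)=0\qquad\text{for all }j\geq m .
\end{equation}

\begin{lem}\label{lem: coprime}
Let $D$ be an irreducible component of $\{F_m=0\}$ which is not a fiber of $\mathcal A$. Then there is $j$ with $m<j\leq m(\Theta+1)$ such that $F_j$ does not vanish identically on $D$.
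\end{lem}

\begin{proof}
Regard $D$ as a compact Riemann surface which is a branched cover of $X$, and on which $s$ is meromorphic in each chart. We claim that $s$ has a pole. If not, its average over the sheets of $D$ is a holomorphic section $s_0$ of $\mathcal A$. Then $h=s_0-\bar z$ is a smooth function on $X$ with $\bar\partial h=-\overline\omega$. By Stokes' theorem $\int_X\omega\wedge\overline\omega=0$, which is absurd.

Choose a pole of $s$ on $D$, lying over $\xi\in X$. Center $z$ at $\xi$ and put $\beta=\beta_\xi$. Let $j\geq m$ be the least index for which $f^{(j)}$ does not vanish at $\xi$, a pole counting as a nonzero value. The function $f^{(m)}$ vanishes at $\xi$ to order at most $m\Theta$, and each differentiation lowers a positive order of vanishing. So $j\leq m(\Theta+1)$.

As $z\to0$ we have, for all $i$ and $l$,
$$f_l^{(i)}(z)=O\big(\max(1,|z|^{\beta-i})\big),\qquad\text{while}\qquad
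|f^{(j)}(z)|\asymp\max(1,|z|^{\beta-j}).$$
The second estimate follows from our assumption on the coefficient of $w^\beta$ if $\beta<j$, and from the choice of $j$ if $\beta>j$. By \eqref{eq: expansion}, as we approach the pole along $D$,
$$F_j=\frac{s^jf^{(j)}(z)}{j!}\Big(1+O\big(|s|^{-1}\big)\Big).$$
So $F_j$ is not identically zero on $D$. In particular $j\neq m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: periodic}]
Put $J=m(\Theta+1)$ and let $F$ be a generic linear combination of $F_{m+1},\dots,F_J$. Let $R$ be the resultant of $F_m$ and $F$, as polynomials in $s$ of degrees $m$ and $J$. Resultants are invariant under translation of the variable, so $R$ is a meromorphic function on $X$, holomorphic off $\Sigma$. It is not identically zero, by Lemma \ref{lem: coprime}. It vanishes at every periodic point, by \eqref{eq: vanish}.

Near $\xi\in\Sigma$, substitute $s=z\sigma$. The functions $z^if_l^{(i)}$ are bounded, so $F_m$ and $F$ become polynomials in $\sigma$ with bounded coefficients. Their resultant with respect to $\sigma$ is $z^{mJ}R$. Thus $R$ has a pole of order at most $mJ(\mu_\xi+1)$ at $\xi$, and its number of zeros is at most
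$$mJ\Theta\leq d^2\,\Theta(\Theta+1)\leq d^2(4g-4)(4g-3).$$
Finally $d\leq 2g+|\Sigma|-1\leq4g-3$, and $d=2$ for a lattice surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: blocking}]
Marked points only add finitely many obstacles, so we may forget them. Apisa and Wright \cite[\S3]{AW} associate to a surface which is not a torus cover a map $\pi$ onto a half-translation surface. It is the composition of a translation covering onto a surface of genus at least two with a map of degree at most two. They prove that if $x$ and $y$ are finitely blocked, then either $\pi(x)=\pi(y)$, or each of $x,y$ is periodic or singular.

By the Riemann-Hurwitz formula, $\pi$ has degree at most $2g-2$. There are at most $2g-2$ singular points. So the number of points finitely blocked from $x$ is at most $(4g-3)^3(4g-4)+4g-4<256g^4$.
\end{proof}

\section{Examples and questions}

\subsection{Example 1}
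Tokarsky's 26-sided room \cite{Tok} is tiled by isosceles right triangles, so its side lengths span a one-dimensional space over $\overline\Q$. By Theorem \ref{thm: rational}, almost every room with the same angles is totally illuminated. By Theorem \ref{thm: open dense}, Tokarsky's room is a limit of open sets of totally illuminated 26-gons. Such a set contains rooms all of whose angles are irrational multiples of $\pi$.

\subsection{Example 2}
The reflex vertex is needed in Theorem \ref{thm: rational} and in Proposition \ref{prop: free}. A rectangle with transcendental aspect ratio has independent sides. Its unfolding is a torus, on which all pairs are finitely blocked and all torsion points are periodic.

\subsection{Questions}
1. Do the totally illuminated polygons have full measure in $\cP_n$? Our argument gives no lower bound on the size of the neighborhoods in \S\ref{sec: vertices}.

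2. Is the number of periodic points in Theorem \ref{thm: periodic} bounded linearly in $g$? The Weierstrass points of hyperelliptic surfaces show that one cannot do better. A linear bound would give a bound for rational $n$-gons, other than those unfolding to torus covers, which is independent of the denominators of the angles.

\end{document}
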